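\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\fu}{{\mathfrak u}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\hG}{\widehat{\Gamma}}
\newcommand{\tG}{\widetilde{\Gamma}}
\newcommand{\rel}{/\!\!/}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\rk}{rk}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\begin{document}
\title[Commensurated subgroups]{Commensurated subgroups of isotropic $S$-arithmetic groups over number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be an absolutely almost simple simply connected algebraic group, defined and isotropic over a number field $K$, and let $\Gamma \subset G(K)$ be an $S$-arithmetic subgroup, where the finite set $S$ contains a nonarchimedean place. We prove that every infinite commensurated subgroup of $\Gamma$ is $S'$-arithmetic for some $S' \subset S$, as conjectured by Margulis and Zimmer. The result is new when the archimedean rank of $G$ is one, in particular for $SL_2(\Z[1/p])$. Together with a theorem of Shalom, Venkataramana and Willis, it settles the conjecture for all non-uniform $S$-arithmetic lattices over number fields.
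\end{abstract}

\maketitle

\section{Introduction}\label{S:I}

Let $G$ be an absolutely almost simple simply connected algebraic group over a number field $K$. Fix a finite set $S$ of places of $K$ containing the set $V_\infty$ of archimedean places, and write $\cO$ and $\cO_S$ for the rings of integers and of $S$-integers. A subgroup $\Gamma \subset G(K)$ is {\it $S$-arithmetic} if it is commensurable with $G(\cO_S)$. In this paper we determine the commensurated subgroups of $\Gamma$ when $G$ is $K$-isotropic and $S \neq V_\infty$.

We first recall the problem. A subgroup $\Lambda$ is {\it commensurated} by $\Gamma$ if $\gamma \Lambda \gamma^{-1}$ is commensurable with $\Lambda$ for all $\gamma \in \Gamma$. Finite subgroups have this property, and so do $S'$-arithmetic subgroups for $V_\infty \subset S' \subset S$. In the late 1970s, Margulis and Zimmer raised the following {\it commensurated subgroup problem} (see \cite[\S 1]{SW}):

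\vskip3mm

\noindent (CmSP) \hskip2mm \parbox{10.6cm}{Assume that $\rk_S G := \sum_{v \in S} \rk_{K_v} G \geq 2$. Is every infinite subgroup $\Lambda \subset \Gamma$ commensurated by $\Gamma$ an $S'$-arithmetic subgroup, for some $V_\infty \subset S' \subset S$?}

\vskip3mm

\noindent They conjectured that the answer is yes, which would strengthen Margulis's normal subgroup theorem.

Like the congruence subgroup problem, (CmSP) amounts to comparing two completions. If a countable group $\Delta$ commensurates a subgroup $\Lambda \subset \Delta$, let $\Delta \rel \Lambda$ be the closure of the image of $\Delta$ in the group of permutations of $\Delta/\Lambda$. This is a second countable totally disconnected locally compact (t.d.l.c.) group, and $\Lambda$ is the preimage in $\Delta$ of one of its compact open subgroups (cf.\ \cite[\S 3]{SW}). Now put
$$
T = S \setminus V_\infty \quad \text{and} \quad G_T = \prod_{v \in T} G(K_v).
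$$
For $\Lambda \subset \Gamma$ as in (CmSP), let $\hG$ be the closure of $\Gamma$ in $(\Gamma \rel \Lambda) \times G_T$, and let $C$ be the kernel of the projection $\pi \colon \hG \to G_T$. The group $C$ is the analogue of the congruence kernel, and the heart of the matter is to show that it is {\it compact}. We do this for isotropic groups, and we do not need $\Lambda$ to be contained in $\Gamma$ at the outset.

\vskip2mm

\noindent {\bf Main Theorem.} {\it Let $G$ be an absolutely almost simple simply connected algebraic group, defined and isotropic over a number field $K$. Let $S \supset V_\infty$ be a finite set of places with $S \neq V_\infty$, and let $\Gamma \subset G(K)$ be an $S$-arithmetic subgroup. If $\Lambda \subset G(K)$ is an infinite subgroup commensurated by $\Gamma$, then $\Lambda \cap \Gamma$ is $S'$-arithmetic for some $V_\infty \subset S' \subset S$.}

\vskip2mm

The inequality $\rk_S G \geq 2$ is automatic here. For example, a commensurated subgroup of $SL_2(\Z[1/p])$ is finite, or commensurable with $SL_2(\Z)$, or of finite index.

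Venkataramana \cite{V1} answered (CmSP) for arithmetic groups of $\Q$-rank $\geq 2$. Shalom and Willis \cite{SW} answered it for split groups over number fields, except for $SL_2$ over $\Q$ and over imaginary quadratic fields. Recently Shalom, Venkataramana and Willis \cite{SVW} treated all isotropic $G$ with $\rk_{V_\infty} G \geq 2$. These arguments need $G(\cO)$ itself to be a lattice of higher rank. The case $\rk_{V_\infty} G = 1$ is left open in \cite{SVW}, where $SL_2(\Z[1/p])$ is singled out. In that case, Fisher, Mj and van Limbeek \cite{FMV} dealt with subgroups $\Lambda$ that are assumed to be normal in a lattice such as $G(\cO)$. The Main Theorem covers the whole remaining case, which includes the $S$-arithmetic groups containing Bianchi groups or non-uniform arithmetic lattices in $SO(n,1)$, $SU(n,1)$, $Sp(n,1)$ and $F_{4(-20)}$. We do not treat anisotropic groups, function fields, or infinite sets $S$.

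Our proof follows the plan by which A.~Rapinchuk and I.~Rapinchuk \cite{RR} proved centrality of the congruence kernel for Chevalley groups over noetherian rings (see also \cite{PRap}). They show that the two topologies agree on root subgroups, which allows them to lift the local groups to the larger completion. They then show that these lifts commute with one another, and use an approximation argument to prove that they centralize the kernel. Since our $\Lambda$ is not normal, commutator calculations are unavailable. We replace them by the dynamics of a single $S$-unit $t$ in a split torus, using Willis's theory as in \cite{SW}. The main new step is Proposition \ref{P:unip}, which produces unipotent elements in $\Lambda$.

\vskip2mm

\noindent {\bf Conventions and notations.} From now on $G$, $S$ and $\Gamma$ are as in the Main Theorem, so that $T \neq \varnothing$. A subset of a locally compact group is {\it bounded} if its closure is compact, and an element is {\it elliptic} if it generates a bounded subgroup. Given a homomorphism from a subgroup of $G(K)$ to a t.d.l.c.\ group, we denote an element and its image by the same letter. We write $\A_f$ for the ring of finite adeles of $K$.

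\section{Unipotent subgroups of $\Gamma$ in totally disconnected groups}\label{S:2}

Choose a $K$-cocharacter $\lambda \colon \mathbb{G}_m \to G$ whose associated parabolic subgroup is a minimal parabolic $K$-subgroup. Let $L$ be the centralizer of $\lambda$, and let $U^+$ and $U^-$ be the unipotent radicals of the parabolic subgroups associated with $\lambda$ and $\lambda^{-1}$. The product map identifies $U^- \times L \times U^+$ with an open subvariety $\Omega \subset G$. We define integral points using an embedding $G \subset GL_n$ for which $\lambda$ is diagonal. Conjugation by $\lambda(a)$ then multiplies each entry of $u - 1$, for $u \in U^+$, by a positive power of $a$; for $u \in U^-$ the powers are negative.

By Dirichlet's $S$-unit theorem, there is $\epsilon \in \cO_S^\times$ such that
$$
|\epsilon|_v < 1 \ \text{ for } v \in T, \qquad |\epsilon|_v > 1 \ \text{ for } v \in V_\infty.
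$$
In particular, $\epsilon \in \cO$. Passing to a subgroup of finite index in $\Gamma$ does not affect the Main Theorem, so we assume that $\Gamma \subset G(\cO_S)$. Replacing $\epsilon$ by a positive power, we also assume that
$$
t := \lambda(\epsilon) \in \Gamma.
$$
Set $\Gamma^\pm = \Gamma \cap U^\pm(K)$ and $F^\pm = \Gamma \cap U^\pm(\cO)$. The groups $F^\pm$ are finitely generated and nilpotent, and
\begin{equation}\label{E:F}
t^{\pm 1} F^\pm t^{\mp 1} \subset F^\pm, \qquad \Gamma^\pm = \bigcup_{j \geq 0} t^{\mp j} F^\pm t^{\pm j}.
\end{equation}
Let $\fu^\pm$ be the Lie algebra of $U^\pm$, regarded as a vector space over $\Q$. The complex eigenvalues of $\Ad t$ on $\fu^\pm$ are conjugates of the numbers $\epsilon^{\pm j}$ with $j > 0$. Hence
\begin{equation}\label{E:eig}
\text{these eigenvalues have modulus $> 1$ on $\fu^+$ and $< 1$ on $\fu^-$.}
\end{equation}

We use two standard facts about unipotent groups (cf.\ \cite[Ch.~II]{R1}, \cite{PlR}).

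\begin{itemize}
\item[(U1)] If $N$ is a unipotent $\Q$-group and $D \subset N(\Q)$ is a subgroup, then the set $\sqrt{D}$ of elements of $N(\Q)$ having a positive power in $D$ is the group of $\Q$-points of the Zariski closure of $D$. Thus $\sqrt{D} = \exp \mathfrak{d}$ for a Lie subalgebra $\mathfrak{d}$ over $\Q$.
\item[(U2)] The group $U^\pm(\cO)$ is dense in the open subgroup $\prod_{v \notin V_\infty} U^\pm(\cO_v)$ of $U^\pm(\A_f)$. Every subgroup of finite index in $U^\pm(\cO)$ or in $U^\pm(\cO_S)$ contains a congruence subgroup.
\end{itemize}

Next, let $H$ be a t.d.l.c.\ group and $h \in H$. The formula
$$
d(V,W) = \log\big([V : V \cap W]\,[W : V \cap W]\big)
$$
defines a conjugation-invariant metric on the set of compact open subgroups of $H$. Fix one such subgroup $V_0$ and put $\ell(h) = d(V_0, hV_0h^{-1})$. The function $\ell$ is symmetric and subadditive. For a compact open subgroup $V$, write $V_\pm = \bigcap_{k \geq 0} h^{\pm k} V h^{\mp k}$. We need the following results.

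\begin{itemize}
\item[(T1)] Every compact open subgroup contains a compact open subgroup $V$ with $V = V_+ V_-$ (\cite[Lemma 1]{W}).
\item[(T2)] There is a compact open subgroup $V$ such that any $g \in V$ for which $\{h^k g h^{-k}\}_{k \in \Z}$ is bounded lies in $V_+ \cap V_-$. Any subgroup tidy for $h$ will do (\cite[Lemma 9]{W}; see also \cite[\S 3]{BW}).
\item[(T3)] If $\ell(h^n) = o(n)$, then $h$ normalizes a compact open subgroup. Indeed, the scale function satisfies $n \log s(h^{\pm 1}) = \log s(h^{\pm n}) \leq \ell(h^n)$, and $s(h) = s(h^{-1}) = 1$ is equivalent to the conclusion (see \cite[\S 2]{SW}).
\item[(T4)] A subgroup of $H$ on which $\ell$ is bounded normalizes a compact open subgroup (\cite{Sc}, \cite{BL}).
\end{itemize}

The idea of the next lemma comes from \cite{SW} and \cite{SVW}. We include a proof for our situation.

\begin{lemma}\label{L:norm}
For any homomorphism from $\Gamma$ to a t.d.l.c.\ group $H$, each of the groups $F^+$ and $F^-$ normalizes a compact open subgroup of $H$.
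\end{lemma}
\begin{proof}
Let $u \in F^\pm$, $u \neq 1$. By the Jacobson--Morozov theorem, there is a $K$-homomorphism $f \colon SL_2 \to G$ with $u = e(1)$, where
$e(a) = f \left( \begin{smallmatrix} 1 & a \\ 0 & 1 \end{smallmatrix} \right)$.
The group $f^{-1}(\Gamma)$ contains a subgroup of finite index in $SL_2(\cO_S)$. So $\Gamma$ contains $e(N\cO)$ for some integer $N \geq 1$, as well as $f(\mathrm{diag}(\eta, \eta^{-1}))$ for some positive power $\eta$ of $\epsilon$. For $a \in N\cO$, set
$$
\nu(a) = \lim_{n \to \infty} \ell(e(na))/n.
$$
The limit exists by subadditivity. The function $\nu$ is subadditive and satisfies $\nu(ka) = |k|\nu(a)$ for $k \in \Z$, so it extends to a seminorm on $K \otimes_\Q \R$. Conjugation by a fixed element changes $\ell$ by a bounded amount, whence $\nu(\eta^2 a) = \nu(a)$ for all $a$. Since $\eta^{-2k} a \to 0$ in $K \otimes_\Q \R$, we get $\nu = 0$. Thus $\ell(u^n) = o(n)$. By (T3), $u$ normalizes a compact open subgroup, and therefore $\ell$ is bounded on $\langle u \rangle$.

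A finitely generated nilpotent group is a product of finitely many cyclic subgroups. So $\ell$ is bounded on $F^\pm$, and (T4) applies.
\end{proof}

\section{Infinite commensurated subgroups contain arithmetic unipotent subgroups}\label{S:3}

\begin{prop}\label{P:unip}
Let $\Lambda \subset G(K)$ be an infinite subgroup commensurated by $\Gamma$. Then $\Lambda \cap F^\pm$ has finite index in $F^\pm$.
\end{prop}
\begin{proof}
The group $\Delta = \langle \Gamma, \Lambda \rangle$ commensurates $\Lambda$. Set $H = \Delta \rel \Lambda$. An element of $\Delta$ is elliptic in $H$ if and only if it has a positive power in $\Lambda$.

\vskip1mm

\noindent {\it Step 1: a big cell in $H$.} By Lemma \ref{L:norm}, there are compact open subgroups $W^\pm \subset H$ normalized by $F^\pm$. Define
$$
A_j^\pm = \bigcap_{k \geq j} t^{\mp k} W^\pm t^{\pm k} \quad (j \in \Z), \qquad Q^\pm = \bigcup_{j \in \Z} A_j^\pm.
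$$
The $A_j^\pm$ are compact subgroups that increase with $j$, and conjugation by $t$ shifts the index. By (\ref{E:F}), $A_j^\pm$ is normalized by $t^{\mp j} F^\pm t^{\pm j}$. Hence $Q^\pm$ is a subgroup normalized by $t$ and by $\Gamma^\pm$.

Given $q \in Q^\pm$ and $a \in \Gamma^\pm$, there is $j$ such that $A_j^\pm$ contains $q$ and is normalized by $a$. Then $(qa)^n \in A_j^\pm a^n$ for all $n \in \Z$, and so
\begin{equation}\label{E:ell}
qa \text{ is elliptic} \iff a \text{ is elliptic}.
\end{equation}
In particular, all elements of $Q^\pm$ are elliptic.

Applying (T1) with $h = t$, we find a compact open subgroup $V \subset W^+ \cap W^-$ with $V = V_+ V_-$. Since $V_+ \subset A_0^-$ and $V_- \subset A_0^+$, we have
\begin{equation}\label{E:cell}
V \subset Q^- Q^+.
\end{equation}

\vskip1mm

\noindent {\it Step 2: a criterion for ellipticity.} Consider the set
$$
D = \{ (a,b) \in \Gamma^+ \times \Gamma^- \mid Q^+ a \cap Q^- b \neq \varnothing \}.
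$$
We claim that {\it if $(a,b) \in D$, then $a$ and $b$ are elliptic.}

Because $\Gamma^\pm$ and $t$ normalize $Q^\pm$, the set $D$ is a subgroup of $\Gamma^+ \times \Gamma^-$, normalized by $(t,t)$. By (U1), $\sqrt{D} = \exp \mathfrak{d}$ for an $\Ad t$-invariant $\Q$-subspace $\mathfrak{d} \subset \fu^+ \oplus \fu^-$. By (\ref{E:eig}), the characteristic polynomials of $\Ad t$ on $\fu^+$ and on $\fu^-$ are coprime, so
$$
\mathfrak{d} = (\mathfrak{d} \cap \fu^+) \oplus (\mathfrak{d} \cap \fu^-).
$$
Thus, if $(a,b) \in D$, then $(a^k, 1) \in D$ for some $k \geq 1$. This says that $Q^+ a^k$ contains an element of $Q^-$, which is elliptic. By (\ref{E:ell}), $a^k$ is elliptic, and hence so is $a$. The argument for $b$ is symmetric.

\vskip1mm

\noindent {\it Step 3: elements of $D$ coming from $\Lambda$.} Let $E^\pm = \sqrt{\Lambda \cap \Gamma^\pm} \subset U^\pm(K)$, and write $E^\pm = \exp \mathfrak{e}^\pm$ as in (U1). Since $\Gamma$ commensurates $\Lambda$, the group $E^\pm$ is normalized by $t$ and by $\Gamma^\pm$. As $\Gamma^\pm$ is Zariski-dense in $R_{K/\Q}(U^\pm)$, it follows that $E^\pm$ is normal in $U^\pm(K)$.

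Let $\Lambda'$ be the finite index subgroup of $\Lambda$ consisting of the elements that map into $V$. Take $\gamma \in \Lambda' \cap \Omega(K)$ and write
$$
\gamma = yzx \quad \text{with } y \in U^-(K), \ z \in L(K), \ x \in U^+(K).
$$
The group $G(K)$ commensurates $\Gamma$, so there is $m_0 \geq 1$ such that $x^{-1} t^{m_0} x$ and $y t^{m_0} y^{-1}$ lie in $\Gamma$. For every $m \in m_0 \Z$, we then have
\begin{equation}\label{E:ab}
a := x^{-1} t^m x t^{-m} \in \Gamma^+, \qquad b := y t^m y^{-1} t^{-m} \in \Gamma^-,
\end{equation}
and, because $z$ commutes with $t$,
\begin{equation}\label{E:key}
\gamma \, (a t^m) \, \gamma^{-1} = b t^m.
\end{equation}
(Identities of this kind are familiar from the congruence subgroup problem in rank one; cf.\ \cite{Se}, \cite{Va}.)

Take $m = m_0$. By (\ref{E:cell}), we can write $\gamma = q_- q_+$ in $H$, with $q_\pm \in Q^\pm$. Then (\ref{E:key}) becomes
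$$
q_+ (a t^m) q_+^{-1} = q_-^{-1} (b t^m) q_-.
$$
The left side lies in $Q^+ a t^m$ and the right side in $Q^- b t^m$. Hence $(a,b) \in D$, and Step 2 gives $a \in E^+$ and $b \in E^-$.

By (\ref{E:ab}), the image of $x$ in $U^+(K)/E^+$ is therefore fixed by $t^m$. Equivalently, the image of $\log x$ in $\fu^+/\mathfrak{e}^+$ is fixed by $\Ad t^m$. In view of (\ref{E:eig}), this forces $x \in E^+$. Similarly, $y \in E^-$. We have shown that
\begin{equation}\label{E:incl}
\Lambda' \cap \Omega(K) \subset E^- L(K) E^+.
\end{equation}

Now let $\mathbf{G} = R_{K/\Q}(G)$. The identity component of the Zariski closure of $\Lambda'$ in $\mathbf{G}$ is a nontrivial $\Q$-subgroup, and it is normalized by $\Gamma$. The group $\Gamma$ is Zariski-dense in $\mathbf{G}$, since it contains $\Gamma^+$ and $\Gamma^-$. As $\mathbf{G}$ is almost $\Q$-simple, $\Lambda'$ is Zariski-dense in $\mathbf{G}$. So (\ref{E:incl}) and (U1) imply that $E^\pm = U^\pm(K)$.

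Thus every element of $F^\pm$ has a positive power in $\Lambda$. Since $F^\pm$ is finitely generated and nilpotent, $\Lambda \cap F^\pm$ has finite index in $F^\pm$.
\end{proof}

\noindent {\bf Remark.} For $\Gamma = SL_2(\Z[1/p])$ and $t = \mathrm{diag}(p, p^{-1})$, Step 2 is very concrete. The group $D \subset \Z[1/p] \times \Z[1/p]$ is stable under $(a,b) \mapsto (p^2 a, p^{-2} b)$, so together with $(a,b)$ it contains
$$
p^2 \cdot (p^2 a, p^{-2} b) - (a,b) = ((p^4 - 1)a, 0).
$$

\section{Proof of the main theorem}\label{S:4}

Let $\Lambda$ be as in the Main Theorem. By Proposition \ref{P:unip}, the group $\Lambda \cap \Gamma$ is infinite, and it is commensurated by $\Gamma$. So we may assume that $\Lambda \subset \Gamma$. Let $\hG$, $\pi$ and $C$ be as in \S \ref{S:I}. Then $\hG$ is a second countable t.d.l.c.\ group containing $\Gamma$ as a dense subgroup, and $\Lambda = \Gamma \cap \Xi$ for an open subgroup $\Xi \subset \hG$. We will use the following known results.

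\begin{itemize}
\item[(A1)] For $v \in T$, the group $G(K_v)$ is generated by $U^+(K_v)$ and $U^-(K_v)$. It is perfect, its proper normal subgroups are finite (\cite[\S 6]{BT}, \cite[\S 7.2]{PlR}), and its proper open subgroups are compact (Tits; see \cite{P}).
\item[(A2)] Let $v \in T$, and let $E$ be a second countable locally compact group with dense commutator subgroup. If $E \to G(K_v)$ is a continuous surjective homomorphism with central kernel, then this kernel is finite. Indeed, its Pontryagin dual embeds in Moore's cohomology group $H^2(G(K_v), \R/\Z)$ (cf.\ \cite{Mo}), which is finite by \cite{PRag}.
\item[(A3)] For any nonzero ideal $\fa \subset \cO_S$, the level $\fa$ congruence subgroups of $U^+(\cO_S)$ and $U^-(\cO_S)$ generate a subgroup of finite index in $G(\cO_S)$. This holds whenever $G$ is isotropic and $\rk_S G \geq 2$ (\cite{Va}, \cite{R2}, \cite{V2}).
\end{itemize}

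We begin by lifting the local unipotent groups to $\hG$. Put $U_T^\pm = \prod_{v \in T} U^\pm(K_v)$, and note that
\begin{equation}\label{E:contr}
t^{\pm k} u t^{\mp k} \to 1 \ \text{ as } k \to \infty, \quad \text{for all } u \in U_T^\pm.
\end{equation}

\begin{lemma}\label{L:lift}
The closure of $\Gamma^\pm$ in $U^\pm(\A_f)$ has the form $U_T^\pm \times Y^\pm$, where $Y^\pm \subset \prod_{v \notin S} U^\pm(\cO_v)$ is compact. The inclusion $\Gamma^\pm \subset \hG$ extends to a continuous homomorphism
$$
\sigma^\pm \colon U_T^\pm \times Y^\pm \to \hG.
$$
It commutes with conjugation by $t$, and $\pi \circ \sigma^\pm$ is the projection to $U_T^\pm$.
\end{lemma}
\begin{proof}
By (U2), the closure of $\Gamma^\pm$ is open in $U^\pm(\A_f)$. It is normalized by $t$, so it contains $U_T^\pm$ by (\ref{E:contr}). This gives the first assertion.

By Proposition \ref{P:unip}, $F^\pm$ is bounded in $\Gamma \rel \Lambda$. It is also bounded in $G_T$, hence in $\hG$. So every open subgroup of $\hG$ meets $F^\pm$ in a subgroup of finite index, and by (U2) contains a congruence subgroup of $U^\pm(\cO)$. Thus the inclusion $\Gamma^\pm \to \hG$ is continuous for the adelic topology on $\Gamma^\pm$. Since $\hG$ is complete, the inclusion extends to the closure. The last two assertions hold on $\Gamma^\pm$, hence everywhere.
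\end{proof}

Set $B^\pm = \sigma^\pm(Y^\pm)$. This is a compact subgroup of $\hG$ that commutes with $\sigma^\pm(U_T^\pm)$. For $x \in U^\pm(K)$, we let $\hat{x} \in \hG$ be the value of $\sigma^\pm$ on the diagonal image of $x$ in $U_T^\pm$. If $x \in \Gamma^\pm$, then $x \in B^\pm \hat{x}$.

For $v \in T$, let $M_v \subset \hG$ be the subgroup generated by $\sigma^+(U^+(K_v))$ and $\sigma^-(U^-(K_v))$. Let $M$ be the subgroup generated by all the $M_v$. By (A1), we have $\pi(M_v) = G(K_v)$. Therefore $\pi$ is surjective and
$$
\hG = CM.
$$
The next lemma takes the place of the density argument in \cite{RR}.

\begin{lemma}\label{L:levi}
For every $c \in C$, the set $\{ t^k c t^{-k} \}_{k \in \Z}$ is bounded.
\end{lemma}
\begin{proof}
Let $\mathcal{L} \subset \hG$ be the subgroup of elements having a bounded orbit under conjugation by $\langle t \rangle$. Choose $V \subset \hG$ as in (T2), with $h = t$. Then $\mathcal{L} \cap V = V_+ \cap V_-$ is compact, so $\mathcal{L}$ is closed.

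Let $\gamma = yzx \in \Gamma \cap \Omega(K)$, with $y \in U^-(K)$, $z \in L(K)$ and $x \in U^+(K)$. We claim that
$$
\gamma' := \hat{y}^{-1} \gamma \, \hat{x}^{-1} \in \mathcal{L}.
$$
Choose $m_0$ as in the proof of Proposition \ref{P:unip}, let $m \in m_0 \Z$, and define $a$ and $b$ by (\ref{E:ab}); then (\ref{E:key}) holds. Write $a = \alpha \hat{a}$ and $b = \beta \hat{b}$, with $\alpha \in B^+$ and $\beta \in B^-$. By Lemma \ref{L:lift}, we have $\hat{a} = \hat{x}^{-1} t^m \hat{x} t^{-m}$ and $\hat{b} = \hat{y} t^m \hat{y}^{-1} t^{-m}$. Since $\alpha$ commutes with $\hat{x}$ and $\beta$ with $\hat{y}$, we obtain
$$
a t^m = \hat{x}^{-1} (\alpha t^m) \hat{x}, \qquad b t^m = \hat{y} (\beta t^m) \hat{y}^{-1}.
$$
So (\ref{E:key}) reads $\gamma' (\alpha t^m) \gamma'^{-1} = \beta t^m$, that is,
$$
t^m \gamma' t^{-m} = \beta^{-1} \gamma' \alpha \in B^- \gamma' B^+.
$$
The set $B^- \gamma' B^+$ is compact and does not depend on $m \in m_0\Z$, which proves the claim.

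Now let $c \in C$, and choose $\gamma_n \in \Gamma$ converging to $c$ in $\hG$. Then $\gamma_n \to 1$ in $G_T$. For large $n$ we therefore have $\gamma_n = y_n z_n x_n \in \Omega(K)$, where $x_n \to 1$ in $U_T^+$ and $y_n \to 1$ in $U_T^-$. By the continuity of $\sigma^\pm$, the elements $\gamma_n' \in \mathcal{L}$ also converge to $c$. As $\mathcal{L}$ is closed, $c \in \mathcal{L}$.
\end{proof}

We can now show that $M$ centralizes $C$ modulo a compact subgroup. The argument is a form of the Mautner phenomenon.

\begin{lemma}\label{L:central}
The closure $C_1$ of $[C, M]$ is a compact normal subgroup of $\hG$ contained in $C$.
\end{lemma}
\begin{proof}
Take $V$ as in the previous proof and set $C_0 = C \cap V$. This is a compact open subgroup of $C$, normalized by $V$. By Lemma \ref{L:levi}, we have $C_0 = C \cap V_+ \cap V_-$, so $C_0$ is also normalized by $t$.

The normalizer of $C_0$ in $\hG$ acts by conjugation on the discrete set $C/C_0$. Fix $c \in C$, and let $N_c$ be the stabilizer of $cC_0$. The subgroup $N_c$ is open, since it contains $V \cap cVc^{-1}$. By Lemma \ref{L:levi}, the $\langle t \rangle$-orbit of $cC_0$ is finite, so $t^m \in N_c$ for some $m \geq 1$. If $g \in \sigma^\pm(U_T^\pm)$, then (\ref{E:contr}) shows that $t^{\pm mk} g t^{\mp mk} \in N_c$ for large $k$, and hence $g \in N_c$. Thus $M \subset N_c$, which means that $c^{-1} g c g^{-1} \in C_0$ for all $g \in M$.

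As $c$ was arbitrary, $[C,M] \subset C_0$. Finally, $[C,M]$ is normalized by $C$ and by $M$, hence by $\hG = CM$.
\end{proof}

Set $\tG = \hG / C_1$. We write $\widetilde{C}$, $\widetilde{M}$ and $\widetilde{M}_v$ for the images of $C$, $M$ and $M_v$ in $\tG$, and keep the notation $\pi$ for the induced map to $G_T$. By construction, $\widetilde{C}$ and $\widetilde{M}$ commute elementwise. Let $J_v$ be the closure of $\widetilde{M}_v$.

\begin{lemma}\label{L:local}
{\rm (1)} For distinct $v, w \in T$, the groups $J_v$ and $J_w$ commute elementwise.

\noindent {\rm (2)} The map $\pi \colon J_v \to G(K_v)$ is surjective and has finite kernel.
\end{lemma}
\begin{proof}
(1) Fix $h \in \widetilde{M}_w$. For $g \in \widetilde{M}_v$, the commutator $[g,h]$ lies in $\widetilde{C} \cap \widetilde{M}$, which is central in $\widetilde{M}$. So $g \mapsto [g,h]$ is a homomorphism from $\widetilde{M}_v$ to an abelian group, and it is trivial on $\widetilde{C} \cap \widetilde{M}_v$. It therefore factors through the perfect group $G(K_v)$, and is trivial. Passing to closures gives (1).

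(2) By (1), we can write $t = c \prod_{w \in T} t_w$ in $\tG$, with $c \in \widetilde{C}$ and $t_w \in \widetilde{M}_w$. Conjugation by $t$ agrees on $\widetilde{M}_v$ with conjugation by $t_v$. The map $u \mapsto u^{-1} t u t^{-1}$ takes $U^\pm(K_v)$ onto itself, because $t$ acts without the eigenvalue $1$ on each quotient of the lower central series. So the generators of $\widetilde{M}_v$ are commutators in $\widetilde{M}_v$, and $J_v$ has dense commutator subgroup. The map $J_v \to G(K_v)$ is surjective, and its kernel $\widetilde{C} \cap J_v$ is central. Now apply (A2).
\end{proof}

\noindent {\it End of the proof of the Main Theorem.} We first show that $C$ is compact. By Lemma \ref{L:local}(1), multiplication defines a continuous homomorphism $\prod_{v \in T} J_v \to \tG$. By Lemma \ref{L:local}(2) and the open mapping theorem, its composition with $\pi$ is proper and has finite kernel. So its image $J$ is closed, and $\widetilde{C} \cap J$ is finite. Moreover, $\tG = \widetilde{C} J$ and $\widetilde{C}$ centralizes $J$, so $J$ is normal in $\tG$.

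Let $W$ be a compact open subgroup of $\tG/J$. The groups $\sigma^\pm(U_T^\pm)$ have trivial image in $\tG/J$, so the image of $\Gamma^\pm$ lies in that of the compact group $B^\pm$. Hence $W$ contains the images of finite index subgroups of $\Gamma^+$ and $\Gamma^-$. By (U2) and (A3), it contains the image of a finite index subgroup of $\Gamma$. Since $\Gamma$ is dense, $W$ has finite index, and $\tG/J$ is compact. The homomorphism $\widetilde{C} \to \tG/J$ is surjective with finite kernel, so the open mapping theorem shows that $\widetilde{C}$ is compact. As $C_1$ is compact, so is $C$.

Recall that $\Lambda = \Gamma \cap \Xi$ with $\Xi$ open. The map $\pi$ is surjective, hence open, so $O = \pi(\Xi)$ is an open subgroup of $G_T$. Since $C$ is compact, $\Xi$ has finite index in $\Xi C = \pi^{-1}(O)$. Therefore $\Lambda$ has finite index in $\Gamma \cap O$.

Let $T'$ be the set of $v \in T$ for which $O$ projects onto $G(K_v)$. For $v \in T'$, the subgroup $O \cap G(K_v)$ is open and normal in $G(K_v)$, so it equals $G(K_v)$ by (A1). For $v \in T \setminus T'$, the projection of $O$ to $G(K_v)$ is compact, again by (A1). Thus $O = G_{T'} \times O'$, where $O'$ is a compact open subgroup of $G_{T \setminus T'}$. It follows that $\Gamma \cap O$, and with it $\Lambda$, is commensurable with $G(\cO_{S'})$ for $S' = V_\infty \cup T'$. \hfill $\Box$

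\vskip2mm

We close with three consequences. When $S = V_\infty$ and $G$ is isotropic, (CmSP) is answered by \cite[Theorems 1 and 2]{SVW}. Combining this with the Main Theorem, whose proof does not depend on \cite{SVW}, we obtain the following.

\begin{cor}
The answer to {\rm (CmSP)} is affirmative for every isotropic group $G$ over a number field and every finite set $S \supset V_\infty$ with $\rk_S G \geq 2$.
\end{cor}

Greenberg and Shalom asked whether a discrete Zariski-dense subgroup of a semisimple Lie group with dense commensurator must be an arithmetic lattice (see \cite{BFMV}). The Main Theorem gives a special case.

\begin{cor}
Let $G$ and $\Gamma$ be as in the Main Theorem. If an infinite subgroup $\Lambda \subset G(K)$ is discrete in $G(K \otimes_\Q \R)$ and is commensurated by $\Gamma$, then $\Lambda$ is commensurable with $G(\cO)$.
\end{cor}
\begin{proof}
The group $\Lambda$ contains a finite index subgroup of $G(\cO)$, which is a lattice in $G(K \otimes_\Q \R)$. A lattice has finite index in any discrete subgroup containing it.
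\end{proof}

Finally, we obtain a form of superrigidity with arbitrary totally disconnected targets (compare \cite{SW}, \cite{SVW}).

\begin{cor}
Let $G$ and $\Gamma$ be as in the Main Theorem, and let $\varphi \colon \Gamma \to H$ be a homomorphism with dense image into a t.d.l.c.\ group. Then either $H$ is discrete and $\ker \varphi$ is finite, or $H$ has a compact normal subgroup $N$ such that $\Gamma \to H/N$ extends to a continuous homomorphism $G_T \to H/N$.
\end{cor}
\begin{proof}
Let $W \subset H$ be a compact open subgroup. Then $\Lambda = \varphi^{-1}(W)$ is commensurated by $\Gamma$, and $\varphi(\Lambda)$ is dense in $W$. If $\Lambda$ is finite, we are in the first case.

Otherwise, the Main Theorem shows that $\varphi(\Gamma \cap G(\cO))$ is bounded. Let $X$ be the closure of $\Gamma$ in $H \times G_T$. The preimage in $X$ of a compact open subgroup of $G_T$ is the closure of a group commensurable with $\Gamma \cap G(\cO)$, so it is compact. Hence $X \to G_T$ is proper. By strong approximation its image is dense, so it is a quotient map, with compact kernel $N \times \{1\}$. The subgroup $N$ is normalized by $\varphi(\Gamma)$, hence by $H$. The required extension is $G_T \simeq X/(N \times \{1\}) \to H/N$.
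\end{proof}

\end{document}
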